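\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\G}{\mathcal G}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\CK}{\mathrm{CK}}

\begin{document}

\title[Stability of SQG filaments in a strain]{Sharp Gevrey threshold for the stability of surface quasi-geostrophic filaments in a strain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the inviscid surface quasi-geostrophic equation in the ambient strain $\gamma(X_1,-X_2)$. The strain stretches the waves on a temperature filament, but it also thins the filament and so accelerates its shear instability. We prove that the regularity of the perturbation decides the outcome, and that the threshold is Gevrey-$2$. For $s>\frac12$ and every $\gamma>0$, a straight Gevrey-$\frac1s$ filament of any amplitude is globally nonlinearly stable under small Gevrey-$\frac1s$ perturbations. For $s<\frac12$, every spectrally unstable Gevrey-$2$ filament, and in particular every symmetric unimodal one, is nonlinearly unstable, however strong the strain. For $s=\frac12$ and large $\gamma$, the critical Gevrey radius is comparable to $1/\gamma$. We also show that every compactly supported Gevrey-$2$ datum generates a global smooth solution once the strain is strong enough.
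\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{The SQG equation in a strain}
The inviscid surface quasi-geostrophic (SQG) equation in a pure strain of rate $\gamma>0$ reads
\begin{equation}\label{sqg}
\left\{\begin{array}{l}
\pa_t\theta+\gamma(X_1\pa_{X_1}-X_2\pa_{X_2})\theta+u\cdot\nabla\theta=0,\\
u=\nabla^\perp(-\Delta)^{-\frac12}\theta,\qquad \nabla^\perp=(-\pa_2,\pa_1).
\end{array}\right.
\end{equation}
Here $\theta$ is the surface temperature, and the strain represents a large-scale flow near a saddle point. The data are posed on $\Omega=\R^2$ or $\Omega=\T\times\R$. In the second case the period in $X_1$ at time $t$ is $2\pi e^{\gamma t}$.

Every profile $\Theta\in C_c^\infty(\R)$ gives an exact solution, the straight filament
\[
\theta=\Theta(e^{\gamma t}X_2),\qquad u=\big(U(e^{\gamma t}X_2),0\big),\qquad \widehat U(\eta)=-i\,\mathrm{sgn}(\eta)\widehat\Theta(\eta).
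\]
We measure the perturbation in the frame of the strain, and set
\[
f(t,x,y)=\theta(t,e^{\gamma t}x,e^{-\gamma t}y)-\Theta(y),\qquad (x,y)\in\Omega .
\]
This change of variables preserves area, so $f$ solves
\begin{equation}\label{pert}
\left\{\begin{array}{l}
\pa_tf+e^{-\gamma t}U\pa_xf+\Theta'v_2+v\cdot\nabla f=0,\\
v=\nabla^\perp\Lambda_t^{-1}f,\qquad \Lambda_t=(-e^{-2\gamma t}\pa_x^2-e^{2\gamma t}\pa_y^2)^{\frac12},\\
f|_{t=0}=f_{in}.
\end{array}\right.
\end{equation}

For a wave $f=e^{ikx}\omega(t,y)$ with $k>0$, the linearized equation is
\begin{equation}\label{lin}
\pa_t\omega=-ie^{\gamma t}\kappa\,\mathcal H_\kappa\omega,\qquad \kappa=ke^{-2\gamma t},
\end{equation}
where
\[
\mathcal H_\kappa=U+\Theta'G_\kappa,\qquad G_\kappa=(\kappa^2-\pa_y^2)^{-\frac12}.
\]
The number $\kappa$ is the physical wavenumber multiplied by the width $e^{-\gamma t}$ of the filament. We call $\Theta$ \emph{spectrally unstable} if, for some $\kappa>0$, the operator $\mathcal H_\kappa$ has a non-real eigenvalue on $L^2(\R)$. This means that the filament has a growing mode in the absence of strain.

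\subsection{Historical comments}
Constantin, Majda and Tabak \cite{CMT} proposed SQG as a model for singularity formation and studied fronts near a hyperbolic saddle. C\'ordoba \cite{Cor} excluded blow-up in the simple hyperbolic scenario. To our knowledge, global regularity for smooth data remains open when $\gamma=0$. Special global smooth solutions were constructed in \cite{CCG,GS,CFMS}. He and Kiselev \cite{HK} found solutions whose derivatives grow exponentially unless they blow up.

Much attention has since gone to filaments. For the two-dimensional Euler equations, Dritschel, Haynes, Juckes and Shepherd \cite{DHJS} found that a moderate strain suppresses the linear instability of a vorticity strip. For SQG the growth rate is inversely proportional to the width of the filament \cite{HPGS,Juc}, so it eventually exceeds any fixed strain rate. Harvey and Ambaum \cite{HA} studied this competition for a strip of uniform temperature, by linear analysis and numerical simulation. They found that the strain stabilizes only for a finite time, and that for every strain rate some perturbations grow large. In the computations of Scott and Dritschel \cite{SD}, repeated thinning and roll-up of filaments drive a cascade towards a singularity. These works lead to the following problem.

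\smallskip
{\it Given a filament and a strain rate, in which spaces do all small perturbations generate global solutions that stay close to the filament?}
\smallskip

We know of no earlier nonlinear theorem on this problem, in either direction. We answer it in the scale of Gevrey classes, with norms
\[
\|f\|_{\G^{s,\lambda}}=\big\|e^{\lambda\langle\nabla\rangle^s}f\big\|_{L^2}.
\]
Throughout, $R,\lambda_0>0$ are fixed, and $\Theta$ is real with compact support in $(-R,R)$.

\begin{theorem}\label{thm-stab}
Let $\Omega=\R^2$ or $\T\times\R$. Let $s\in[\frac12,1)$, $0<\lambda\le\lambda_0$, $\gamma>0$ and $\Theta\in\G^{s,2\lambda_0}(\R)$. If $s=\frac12$, assume also that
\begin{equation}\label{strong}
\gamma\lambda\ge C_*\|\Theta\|_{\G^{1/2,2\lambda_0}},
\end{equation}
where $C_*$ depends only on $R$ and $\lambda_0$. There exist $\ep_0,\lambda',C>0$ such that every real $f_{in}$ supported in $\{|y|\le R\}$ with $\|f_{in}\|_{\G^{s,\lambda}}=\ep\le\ep_0$ generates a global smooth solution of \eqref{pert} with the following properties.

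\noindent 1. Global stability:
\begin{equation}\label{glob}
\sup_{t\ge0}\|f(t)\|_{\G^{s,\lambda'}}\le C\ep .
\end{equation}
2. Scattering: for some $f_\infty$ supported in $\{|y|\le R+1\}$,
\begin{equation}\label{scat}
\|f(t)-f_\infty\|_{\G^{s,\lambda'}}\le C\ep(1+\gamma t)e^{-\gamma t}.
\end{equation}
When $s=\frac12$ one can take $\ep_0=c\gamma$, with $c,C,\lambda'$ depending only on $R,\lambda,\lambda_0$.
\end{theorem}

The case $\Theta=0$ gives global regularity for large data.

\begin{corollary}\label{cor-large}
Let $\theta_{in}\in\G^{1/2,\lambda}(\Omega)$ be nonzero and supported in $\{|X_2|\le R\}$. If $\gamma\ge C(R,\lambda)\|\theta_{in}\|_{\G^{1/2,\lambda}}$, then the solution of \eqref{sqg} is smooth for all $t\geq0$, and $e^{-\gamma t}\|\nabla\theta(t)\|_{L^\infty}$ has a finite positive limit.
\end{corollary}

Our second theorem shows that the exponent $\frac12$ and the condition \eqref{strong} are sharp.

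\begin{theorem}\label{thm-inst}
Let $\Omega=\T\times\R$ and let $\Theta\in\G^{1/2,2\lambda_0}(\R)$ be spectrally unstable. This holds whenever $\Theta$ is nonzero, even, and nonincreasing on $[0,\infty)$. There exist $c,\delta>0$, depending only on $\Theta,R,\lambda_0$, with the following property.

For every $\gamma>0$ and every sufficiently large integer $N$, there is a real $f_{in}$, $\frac{2\pi}N$-periodic in $x$ and supported in $\{|y|\le R\}$, with
\begin{equation}\label{small}
\|f_{in}\|_{\G^{1/2,\,c/(1+\gamma)}}\le e^{-c\sqrt N/\gamma},
\end{equation}
and a time $T$ with $e^{\gamma T}\le c^{-1}\sqrt N$, such that the solution of \eqref{pert} is smooth on $[0,T]$ and satisfies:

\noindent 1. Nonlinear instability:
\[
\|f(T)\|_{L^2}\ge\delta,\qquad \|f(T)\|_{L^\infty}\ge\delta .
\]
2. Norm inflation:
\[
\|f(T)\|_{H^p}\ge\delta N^p\quad\text{for all }p\ge0 .
\]
\end{theorem}

\begin{remark}
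The data in \eqref{small} tend to zero in every Sobolev space and in every $\G^{s,\lambda}$ with $s<\frac12$. No strain, however strong, stabilizes the filament in these spaces. Since $\Theta$ may be arbitrarily small, the bound \eqref{glob} also fails for $s<\frac12$ near the zero solution on $\T\times\R$. In the class Gevrey-$2$, for large $\gamma$, the critical radius lies between $c/\gamma$ and $C/\gamma$.
\end{remark}

\begin{remark}
The width at which rough perturbations can first break the filament is determined up to constants. The $H^3$ energy estimate for \eqref{pert} gives
\[
\frac d{dt}\|f\|_{H^3}\le Ce^{\gamma t}(1+\|f\|_{H^3})\|f\|_{H^3}.
\]
So a perturbation of size $\ep$ in $H^3$ stays below $\sqrt\ep$ while $e^{\gamma t}\le c\gamma|\log\ep|$. For small $\ep$, Theorem \ref{thm-inst} with $\sqrt N\approx\gamma|\log\ep|$ gives one that reaches size $\delta$ when $e^{\gamma t}\le C\gamma|\log\ep|$. The critical width is therefore of order $(\gamma|\log\ep|)^{-1}$. This agrees with the $1/\gamma$ scaling of the vortex radii observed in \cite{HA}.
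\end{remark}

\begin{remark}
The proof of Corollary \ref{cor-large} uses only that $u$ is divergence free and is given by a bounded Fourier multiplier. It applies equally to the incompressible porous media equation in a strain.
\end{remark}

\begin{remark}
Our results do not decide global regularity for $\gamma=0$, and Theorem \ref{thm-inst} does not assert blow-up. We do not prove instability for compactly supported data on $\R^2$, and we do not know whether every nonzero profile is spectrally unstable.
\end{remark}

\subsection{Stretching and the filament instability}
Equation \eqref{lin} displays the mechanism. The growth rate carries the factor $e^{\gamma t}$, while $\kappa$ decreases like $e^{-2\gamma t}$. A wave with $k=N$ crosses the unstable band $\kappa\approx1$ when $e^{\gamma t}\approx\sqrt N$. It stays there for a time of order $1/\gamma$, and should be amplified by $\exp(c\sqrt N/\gamma)$. Stabilization by the stretching of waves is a classical idea; see Moore and Griffith-Jones \cite{MG} for vortex sheets. For a spectrally unstable filament that is regular enough, our results are as follows.

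\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
Perturbation & Strain & Outcome & Reference\\
\hline
$\G^{s,\lambda}$, $s>\frac12$ & any $\gamma>0$ & stable & Theorem \ref{thm-stab}\\
\hline
$\G^{1/2,\lambda}$, $\lambda\le\lambda_0$ & $\gamma\lambda\ge C$ & stable & Theorem \ref{thm-stab}\\
\hline
$\G^{1/2,\lambda}$ & $(1+\gamma)\lambda\le c$ & unstable & Theorem \ref{thm-inst}\\
\hline
$\G^{s,\lambda}$, $s<\frac12$, or $H^p$ & any $\gamma>0$ & unstable & Theorem \ref{thm-inst}\\
\hline
\end{tabular}
\end{center}

A Gevrey-$2$ threshold also occurs for the Euler equations near Couette flow \cite{BM,DM}. There it comes from chains of nonlinear echoes, whereas here it comes from a transient linear instability. Ambient flows, including strains, are known to suppress blow-up in diffusive models such as the Keller--Segel system \cite{KX,HT}. Corollary \ref{cor-large} requires no diffusion.

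For the stability proof we use the method of Bedrossian and Masmoudi \cite{BM}. A toy model determines a time-dependent Fourier multiplier, and the commutator is split into transport and reaction. The gain needed in our setting comes from localizing the velocity to the filament.

The instability proof has two difficulties. First, a wave must be carried from $t=0$ to the unstable band, through wavenumbers at which we know nothing about the spectrum. We do this with a conserved pairing and interpolation. Second, the high-order expansion of Grenier \cite{Gre} normally requires a linear solution that grows at nearly the maximal rate, and we have none. Instead we choose the amplitude and the stopping time by maximizing over all terms of the expansion. As in Bardos, Guo and Strauss \cite{BGS}, high norms are controlled by the $L^2$ norm during exponential growth.

\subsection{Notation and conventions}
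We write $\xi=(k,\eta)$ for the frequency of $(x,y)$ and $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. On $\T\times\R$, integrals in $k$ are sums, and $P_{\ne}$ removes the average in $x$. A Fourier multiplier and its symbol have the same name. The $L^2$ norm and inner product are $\|\cdot\|$ and $(\cdot,\cdot)$.

When $\xi=\xi'+\xi''$, we set $r=\langle\xi\rangle$, $r'=\langle\xi'\rangle$ and $r''=\langle\xi''\rangle$. Primes on the symbols $A,W,\mu$ denote evaluation at $\xi'$ or $\xi''$. The notation $a\lesssim b$ means $a\le Cb$, and $a\approx b$ means $a\lesssim b\lesssim a$.

We use two standard facts. For every $\beta'<1$ there are cut-off functions, equal to $1$ on a given compact interval and supported in a given neighborhood of it, whose Fourier transforms are $O(e^{-2|\eta|^{\beta'}})$. Also, the symbol of $\nabla^\perp\Lambda_t^{-1}$ is bounded by $e^{\gamma t}$. Hence the energy method \cite[Chapter 3]{MB} gives a unique local $H^3$ solution of \eqref{pert}. It continues, and keeps any higher Sobolev regularity, as long as its $H^3$ norm is bounded.

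\section{Proof of the main results}
This section states the key propositions and deduces the theorems from them.

\subsection{Main energy estimate}
For Theorem \ref{thm-stab} we may take $\gamma=1$, after replacing $\theta(t)$ by $\gamma^{-1}\theta(t/\gamma)$. Set $\beta=\max(s,\frac34)$ and fix $\beta'\in(\beta,1)$. Let $\chi(y)$ be a real cut-off with $\chi=1$ on $[-R-1,R+1]$ and $|\widehat\chi(\eta)|\lesssim e^{-2|\eta|^{\beta'}}$. We first solve the localized equation
\begin{equation}\label{loc}
\begin{aligned}
&\pa_tf+\mathcal N(f)=0,\qquad \mathcal N(f)=e^{-t}U\pa_xf+\Theta'\tilde v_2+\tilde v\cdot\nabla f,\\
&\tilde v=\chi\nabla^\perp\Lambda_t^{-1}(\chi f).
\end{aligned}
\end{equation}

Define
\begin{equation}\label{weights}
\mu(t,r)=\min\big(e^t,\ r^{\frac34}e^{-\frac t2}\big),\qquad w(t,r)=r^s+\frac13\int_t^\infty\mu(t',r)\,dt'.
\end{equation}
Let $\ell(t)$ be a $C^1$ function with values in $[\ell_\infty,\lambda/2]$, where $\ell_\infty>0$. Our multiplier is
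\[
A(t,\xi)=e^{W(t,\xi)},\qquad W(t,\xi)=\ell(t)\,w(t,\langle\xi\rangle).
\]
We also regard $\mu$ as the symbol $\mu(t,\langle\xi\rangle)$, and put
\[
\CK_\mu=\|\sqrt\mu Af\|^2,\qquad \CK_\ell=e^{-\frac t2}\|\sqrt WAf\|^2 .
\]

\begin{proposition}\label{prop-energy}
Let $f\in L^2(\Omega)$ be real, with $\widehat f$ compactly supported. Then
\begin{align}
|(Af,A\mathcal N(f))|&\le\big(C_1\|\Theta\|_{\G^{s,2\lambda_0}}+C_2\|Af\|\big)(\CK_\mu+\CK_\ell),\label{energy}\\
\|\tilde v\|_{L^\infty}&\le C_2e^{-\frac t2}\|Af\|.\label{vinf}
\end{align}
The constant $C_1$ depends only on $s,R,\lambda_0$. The constant $C_2$ depends also on $\ell_\infty$.
\end{proposition}

The proof occupies Sections \ref{sec-toy}--\ref{sec-rt}.

\subsection{Change of time and the growth estimates}
For Theorem \ref{thm-inst} we keep $\gamma$ general, and use
\[
\tau=\gamma^{-1}e^{\gamma t}\ge\tau_{in}:=\gamma^{-1},\qquad D=(D_1,D_2)=\big((\gamma\tau)^{-2}\pa_x,\ \pa_y\big).
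\]
Since $\Lambda_t=e^{\gamma t}|D|$, equation \eqref{pert} becomes
\begin{equation}\label{fast}
\begin{aligned}
&\pa_\tau f+\mathcal Lf+Q(f,f)=0,\\
&\mathcal Lf=UD_1f+\Theta'D_1|D|^{-1}f,\qquad Q(f,g)=D^\perp|D|^{-1}f\cdot Dg .
\end{aligned}
\end{equation}
Given $N$, we write
\[
L=\frac{\sqrt N}\gamma,\qquad \kappa(\tau)=\frac{N}{(\gamma\tau)^2}=\frac{L^2}{\tau^2}.
\]
In the next two propositions $\Theta\in\G^{1/2,2\lambda_0}$ is spectrally unstable. All constants depend only on $\Theta,R,\lambda_0$, and $N$ is large depending also on $\gamma$.

\begin{proposition}\label{prop-lin}
There exist $\kappa_1,c_1>0$ such that, with $\tau_1=L/\sqrt{\kappa_1}$, the equation $\pa_\tau f_1+\mathcal Lf_1=0$ has a solution $f_1=\mathrm{Re}(e^{iNx}\omega(\tau,y))$ for which $f_1(\tau_{in})$ is supported in $\{|y|\le R\}$ and
\[
\|f_1(\tau_{in})\|_{\G^{1/2,\,c_1/(1+\gamma)}}\le1,\qquad \max_{\tau_{in}\le\tau\le\tau_1}\|f_1(\tau)\|\ge e^{c_1L}.
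\]
\end{proposition}

\begin{proposition}\label{prop-nl}
There is a constant $\delta>0$ with the following property. For some $a\in[0,e^{-c_1L/2}]$ and some $\tau_*\in[\tau_{in},\tau_1]$, the solution of \eqref{fast} with datum $af_1(\tau_{in})$ is smooth on $[\tau_{in},\tau_*]$, and $\|P_{\ne}f(\tau_*)\|\ge\delta$.
\end{proposition}

\begin{proposition}\label{prop-spec}
Every nonzero even $\Theta\in C_c^\infty(\R)$ that is nonincreasing on $[0,\infty)$ is spectrally unstable.
\end{proposition}

These are proved in Section \ref{sec-lin}, Section \ref{sec-nl} and Appendix \ref{app}.

\subsection{Conclusion of the proof}
\begin{proof}[Proof of Theorem \ref{thm-stab}]
Let $\Pi_n$ be the projection onto $\{|\xi|\le n\}$, and solve
\[
\pa_tf_n+\Pi_n\mathcal N(f_n)=0,\qquad f_n(0)=\Pi_nf_{in}.
\]
This is a locally Lipschitz ordinary differential equation in $\Pi_nL^2$. By Lemma \ref{lem-weight}(a) below, $\|Af_n(0)\|\le\ep$. As long as
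\begin{equation}\label{boot}
C_1\|\Theta\|_{\G^{s,2\lambda_0}}+C_2\|Af_n\|\le M,
\end{equation}
Proposition \ref{prop-energy} gives
\begin{equation}\label{ode}
\frac12\frac d{dt}\|Af_n\|^2\le\int\Big[\frac{\dot\ell}\ell W-\frac\ell3\mu+M\big(\mu+e^{-\frac t2}W\big)\Big]|A\widehat f_n|^2\,d\xi .
\end{equation}
We take $\ell(0)=\lambda/2$, and choose $M$ and $\ell$ in two cases.

\emph{Case $s=\frac12$.} Take $\dot\ell=-\frac14e^{-t/2}\ell$, so that $\ell\ge\ell_\infty:=\lambda/4$. Take $M=\lambda/(12+4\lambda_0)$. Then $M\le\min(\frac14,\frac\ell3)$, and the bracket in \eqref{ode} is nonpositive. With $C_*=2C_1(12+4\lambda_0)$, condition \eqref{strong} says that $C_1\|\Theta\|_{\G^{1/2,2\lambda_0}}\le M/2$.

\emph{Case $s>\frac12$.} Fix $s'\in(\frac12,\min(s,\frac34))$ and let $\nu=2s'-1\in(0,\frac12)$. A weighted geometric mean of the two terms defining $\mu$ gives $\mu\le r^{s'}e^{-\nu t}$. Take
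\[
M=C_1\|\Theta\|_{\G^{s,2\lambda_0}}+1,\qquad \dot\ell=-(M+1)e^{-\nu t}\ell .
\]
Then $\ell_\infty=\lim\ell>0$, and the bracket in \eqref{ode} is at most
\[
e^{-\nu t}\big(Mr^{s'}-\ell_\infty r^s\big)\le Ce^{-\nu t}.
\]

In both cases \eqref{boot} implies $\|Af_n(t)\|\le C\ep$. For small $\ep$ this makes \eqref{boot} strict. By continuity, $f_n$ is global and the bound holds for all $t$ and $n$.

In particular, $f_n$ is uniformly bounded in $H^3$. On bounded time intervals the $L^2$ estimate for the difference gives
\[
\frac d{dt}\|f_n-f_{n'}\|\le C\big(\|f_n-f_{n'}\|+n^{-1}\big),\qquad n'>n.
\]
So $f_n$ converges to a global solution $f$ of \eqref{loc}, and
\[
\|f(t)\|_{\G^{s,\ell_\infty}}\le\|Af(t)\|\le C\ep.
\]

The function $\Theta+f$ is transported by the field $(e^{-t}U,0)+\tilde v$. By \eqref{vinf}, $\int_0^\infty\|\tilde v\|_{L^\infty}dt\le\frac12$ for small $\ep$. Hence $\Theta+f$ and $f$ are supported in $\{|y|\le R+\frac12\}$. Thus $\chi f=f$, and $\tilde v=v$ on the support of $\nabla(\Theta+f)$. So $f$ solves \eqref{pert}, and \eqref{glob} holds with $\lambda'=\ell_\infty/2$.

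Lemma \ref{lem-ell} below, with $B=e^{\lambda'r^s}$, gives $\|\tilde v\|_{\G^{s,\lambda'}}\le C\ep(1+t)e^{-t}$. By Young's inequality, $\|\pa_tf\|_{\G^{s,\lambda'}}$ obeys the same bound. Integrating in time gives \eqref{scat}.

When $s=\frac12$, all the constants above depend only on $R,\lambda,\lambda_0$. Undoing the normalization $\gamma=1$ gives the last assertion of the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-large}]
Apply Theorem \ref{thm-stab} with $\Theta=0$, $s=\frac12$ and $\lambda_0=\lambda$. Since $\nabla_X\theta=(e^{-\gamma t}\pa_xf,e^{\gamma t}\pa_yf)$, the limit equals $\|\pa_yf_\infty\|_{L^\infty}$. It is positive, because $f_\infty$ is supported in a strip and $\|f_\infty\|=\|\theta_{in}\|\ne0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-inst}]
The assertion about even profiles is Proposition \ref{prop-spec}. Take $f_{in}=af_1(\tau_{in})$ from Proposition \ref{prop-nl}, and define $T$ by
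\[
e^{\gamma T}=\gamma\tau_*\le\sqrt{N/\kappa_1}.
\]
Then \eqref{small} holds, and $\|P_{\ne}f\|\ge\delta$ at time $T$. The solution is $\frac{2\pi}N$-periodic, so $\|f\|_{H^p}\ge N^p\|P_{\ne}f\|$.

Finally, $\Theta+f$ is transported by a divergence-free field, and therefore
\[
\|f(T)\|_{L^1}\le2\|\Theta\|_{L^1(\Omega)}+\|f_{in}\|_{L^1}\le C.
\]
It follows that $\|f(T)\|_{L^\infty}\ge\delta^2/C$. We conclude by decreasing $\delta$.
\end{proof}

\section{Toy model and the multiplier}\label{sec-toy}
In Sections \ref{sec-toy}--\ref{sec-rt} we have $\gamma=1$. Implicit constants depend only on $s,R,\lambda_0$, and $C_2$ denotes constants that may depend also on $\ell_\infty$.

\subsection{Formal derivation}
This subsection explains the choice \eqref{weights} and is not used in the proofs. The dangerous term is the cross-stream velocity at a high frequency $k$, acting on the gradient of the filament. With $\kappa=|k|e^{-2t}$, its symbol has size
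\[
e^t\frac{\kappa}{\sqrt{\kappa^2+\eta^2}}.
\]
The supremum in $\eta$ is $e^t$, which would lead to double exponential growth. However, a function supported in a strip cannot concentrate at $|\eta|\lesssim\kappa$ when $\kappa$ is small. Averaging over $|\eta|\le1$ leads to the toy model
\[
\pa_tf_k=e^t\kappa\,\mathrm{arsinh}(1/\kappa)\,f_k .
\]
The rate is at most a multiple of $e^t\min(1,\kappa^{3/4})=\mu(t,|k|)$, whose time integral is of order $|k|^{1/2}$.

\subsection{Properties of the multiplier}
\begin{lemma}\label{lem-weight}
For $t\ge0$ and $\xi=\xi'+\xi''$, the following hold.
\begin{itemize}
\item[(a)] $\ell_\infty r^s\le W\le\lambda r^s$ and $e^{-t/2}\le\mu\le re^{-t/2}$.
\item[(b)] $A\le A'A''$. If $r''\le r'$, then $A\le A'(A'')^\beta$.
\item[(c)] $r'|A-A'|\le2(r'')^2\sqrt{WW'}\max(A,A')$.
\item[(d)] $\mu\le2r''\mu'$ and $\mu'\le2r''\mu$.
\end{itemize}
\end{lemma}
\begin{proof}
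The two terms defining $\mu$ agree when $e^t=\sqrt r$, so $\int_0^\infty\mu\,dt=3\sqrt r-1$. Hence $r^s\le w\le2r^s$, and (a) follows.

As a function of $r\ge0$, $w$ is increasing and concave, vanishes at $0$, and satisfies $r\pa_rw\le\beta w$. In particular it is subadditive. Since $r\le r'+r''$, we get $A\le A'A''$. If $r''\le r'$, concavity gives
\[
w(r)\le w(r')+r''\pa_rw(r')\le w(r')+r''\pa_rw(r'')\le w(r')+\beta w(r'').
\]
This proves (b).

Let $r_m=\min(r,r')$. Since $|r-r'|\le r''$, concavity also gives
\[
|W-W'|\le\frac{r''}{r_m}\min(W,W').
\]
Combining this with $r'\le2r''r_m$ and $|A-A'|\le\max(A,A')|W-W'|$, we obtain (c).

Finally, $\mu$ is nondecreasing in $r$ and $\mu/r$ is nonincreasing. Both $r/r'$ and $r'/r$ are at most $2r''$, which gives (d).
\end{proof}

\section{Elliptic estimates}
With $\kappa=|k|e^{-2t}$, define
\[
\Gamma_t(k)=e^{-t}+e^t\kappa\,\mathrm{arsinh}(1/\kappa),\qquad \Gamma_t(0)=e^{-t}.
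\]
The quantity $\kappa\,\mathrm{arsinh}(1/\kappa)$ is bounded by multiples of $\min(1,\kappa^{3/4})$ and of $\kappa\log(2+1/\kappa)$. Therefore
\begin{equation}\label{Gamma}
\Gamma_t(k)\lesssim\mu(t,\langle k\rangle),\qquad \Gamma_t(k)\lesssim\langle k\rangle(1+t)e^{-t}.
\end{equation}

\begin{lemma}\label{lem-ell}
Let $B>0$ be a symbol with $B(k,\eta)\le C_Be^{C_B|\eta-\eta'|^\beta}B(k,\eta')$ for all $k,\eta,\eta'$. Then
\[
\|B\tilde v\|\le C\|\Gamma_tBf\|,
\]
where $C$ depends only on $C_B,\beta,\beta'$ and $\chi$.
\end{lemma}
\begin{proof}
The symbol $\mathfrak m$ of $\nabla^\perp\Lambda_t^{-1}$ satisfies
\[
|\mathfrak m(k,\eta)|\le e^{-t}+e^t\frac\kappa{\sqrt{\kappa^2+\eta^2}}.
\]
The right side is nonincreasing in $|\eta|$. Its integral over any interval of length $2$ is therefore at most $2\Gamma_t(k)$.

For fixed $k$, the kernel of the map $\widehat f(k,\cdot)\mapsto\widehat{\tilde v}(k,\cdot)$ is bounded by a multiple of
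\begin{align*}
&\int|\widehat\chi(\eta-\eta_1)|\,|\mathfrak m(k,\eta_1)|\,|\widehat\chi(\eta_1-\eta')|\,d\eta_1\\
&\qquad\lesssim e^{-|\eta-\eta'|^{\beta'}}\int e^{-|\eta-\eta_1|^{\beta'}}|\mathfrak m(k,\eta_1)|\,d\eta_1
\lesssim\Gamma_t(k)e^{-|\eta-\eta'|^{\beta'}}.
\end{align*}
Since $\beta'>\beta$, the lemma follows from Young's inequality in $\eta$.
\end{proof}

\begin{corollary}\label{cor-ell}
We have
\begin{align}
\|\mu^{-\frac12}A\tilde v\|&\lesssim\CK_\mu^{\frac12},\label{high}\\
\|r^2A^\beta\widehat f\|_{L^1}+e^{\frac t2}\|r^2A^\beta\widehat{\tilde v}\|_{L^1}&\le C_2\|Af\|.\label{low}
\end{align}
\end{corollary}
\begin{proof}
By Lemma \ref{lem-weight}, the symbols $\mu^{-1/2}A$ and $r^4A^\beta$ satisfy the hypothesis of Lemma \ref{lem-ell}, with $C_B$ depending only on $s$ and $\lambda_0$. The first one, together with \eqref{Gamma}, gives \eqref{high}. Since $r^{-2}\in L^2$, the second one gives
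\[
\|r^2A^\beta\widehat{\tilde v}\|_{L^1}\lesssim\|r^4A^\beta\tilde v\|\lesssim e^{-\frac t2}\|r^5A^\beta f\|.
\]
Now $r^5A^{\beta-1}\le r^5e^{-(1-\beta)\ell_\infty r^s}\le C_2$. The bound for $\widehat f$ follows in the same way.
\end{proof}

\section{Reaction and transport}\label{sec-rt}
We now prove Proposition \ref{prop-energy}. The bound \eqref{vinf} is contained in \eqref{low}.

\subsection{Terms involving the filament}
Let
\[
[\Theta]=\int\langle\eta\rangle^2e^{\lambda_0\langle\eta\rangle^s}|\widehat\Theta(\eta)|\,d\eta\lesssim\|\Theta\|_{\G^{s,2\lambda_0}}.
\]
In these terms $\xi''=(0,\eta'')$ is the frequency of $U$ or $\Theta'$, and $A''\le e^{\lambda_0\langle\eta''\rangle^s}$.

We have $(Af,U\pa_xAf)=0$, $|\widehat U|=|\widehat\Theta|$ and $|k|\le r'$. Lemma \ref{lem-weight}(b),(c) and Young's inequality give
\[
e^{-t}|(Af,A(U\pa_xf))|=e^{-t}|(Af,[A,U]\pa_xf)|\lesssim[\Theta]\,\CK_\ell .
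\]
Lemma \ref{lem-weight}(b),(d) and \eqref{high} give
\[
|(Af,A(\Theta'\tilde v_2))|\le\CK_\mu^{\frac12}\|\mu^{-\frac12}A(\Theta'\tilde v_2)\|\lesssim[\Theta]\,\CK_\mu .
\]
These constants do not depend on $\ell_\infty$, and they define $C_1$.

\subsection{The nonlinear term}
Integrating by parts,
\[
(Af,A(\tilde v\cdot\nabla f))=-\frac12\int(\nabla\cdot\tilde v)|Af|^2\,dxdy+(Af,[A,\tilde v\cdot\nabla]f).
\]
By \eqref{low} and $\mu\ge e^{-t/2}$, the first term is at most $C_2\|Af\|\CK_\mu$ in absolute value. The second is bounded by a multiple of
\[
\iint|A\widehat f(\xi)|\;r'|A-A'|\;|\widehat f(\xi')|\,|\widehat{\tilde v}(\xi'')|\,d\xi'd\xi''=\mathrm T+\mathrm R .
\]
The transport part $\mathrm T$ is the integral over $\{r''\le r'\}$. The reaction part $\mathrm R$ is the integral over $\{r'<r''\}$.

In the transport region, $\max(A,A')\le A'(A'')^\beta$. By Lemma \ref{lem-weight}(c) and \eqref{low},
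\[
\mathrm T\lesssim\|r^2A^\beta\widehat{\tilde v}\|_{L^1}\|\sqrt WAf\|^2\le C_2\|Af\|\,\CK_\ell .
\]

In the reaction region we exchange the roles of $\xi'$ and $\xi''$ in Lemma \ref{lem-weight}. This gives
\[
|A-A'|\le\max(A,A')\le A''(A')^\beta,\qquad \mu''\le2r'\mu.
\]
By \eqref{high} and \eqref{low},
\[
\mathrm R\lesssim\|\sqrt\mu Af\|\,\|\mu^{-\frac12}A\tilde v\|\,\|r^2A^\beta\widehat f\|_{L^1}\le C_2\|Af\|\,\CK_\mu .
\]
Adding these bounds proves \eqref{energy}. \qed

\section{Linear growth}\label{sec-lin}
This section proves Proposition \ref{prop-lin}. With $\kappa=\kappa(\tau)$, the wave $e^{iNx}\omega(\tau,y)$ solves the linear part of \eqref{fast} exactly when
\begin{equation}\label{primal}
\pa_\tau\omega=-i\kappa\mathcal H_\kappa\omega .
\end{equation}
We also use the dual equation
\begin{equation}\label{dual}
\pa_\tau\zeta=-i\kappa\mathcal H_\kappa^*\zeta,\qquad \mathcal H_\kappa^*=U+G_\kappa\Theta'.
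\end{equation}
Both generators are bounded on $L^2(\R;\mathbb C)$ and norm continuous in $\tau$, so both equations can be solved forward and backward. The pairing $(\omega,\zeta)$ of a solution of \eqref{primal} with a solution of \eqref{dual} is constant in time. Since $\mathcal H_\kappa\Theta'=\Theta'\mathcal H_\kappa^*$, the function $\Theta'\zeta$ solves \eqref{primal} whenever $\zeta$ solves \eqref{dual}.

\subsection{Growth in the unstable band}
Fix $\kappa_0>0$ such that $\mathcal H_{\kappa_0}$ has a non-real eigenvalue, and put $\tau_0=L/\sqrt{\kappa_0}$. For large $N$ we have $\tau_0>\tau_{in}$.

\begin{lemma}\label{lem-band}
There exist $\kappa_1\in(0,\kappa_0)$, $c_0>0$ and a finite set $\mathcal E\subset\G^{1/2,\lambda_0}(\R)$, independent of $N$ and $\gamma$, such that the following holds for large $L$. Let $\tau_1=L/\sqrt{\kappa_1}$. There are solutions $\zeta_0,\zeta_1$ of \eqref{dual} with $\zeta_j(\tau_j)\in\mathcal E$ for $j=0,1$, and
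\[
|(\Theta'\zeta_0,\zeta_1)|\ge e^{c_0L}.
\]
\end{lemma}
\begin{proof}
The operator $\mathcal H_{\kappa_0}$ commutes with complex conjugation. So it has an eigenvalue $z$ with $\mathrm{Im}\,z>0$. Let $\omega_*$ be an eigenfunction.

The bounded operator $\mathcal B=-i\kappa_0\mathcal H_{\kappa_0}$ is a compact perturbation of a skew-adjoint one. Its spectrum in the open right half-plane consists of eigenvalues of finite multiplicity, which can accumulate only at the imaginary axis. Choose $\sigma\in(0,\kappa_0\mathrm{Im}\,z)$ such that no point of the spectrum has real part $\sigma$. Let $P$ be the Riesz projection for the spectrum to the right of $\sigma$. It has finite rank, and $P\omega_*=\omega_*$.

Define $E=E_+-E_-$, where
\begin{align*}
E_+(\omega)&=\int_0^\infty\|e^{-t(\mathcal B-\sigma)}P\omega\|^2dt\approx\|P\omega\|^2,\\
E_-(\omega)&=\int_0^\infty\|e^{t(\mathcal B-\sigma)}(1-P)\omega\|^2dt\approx\|(1-P)\omega\|^2 .
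\end{align*}
The upper bounds follow from the spectral radius formula, and the lower bounds from the boundedness of $\mathcal B$. Along solutions of $\pa_\tau\omega=\mathcal B\omega$,
\[
\frac{dE}{d\tau}=2\sigma E+\|P\omega\|^2+\|(1-P)\omega\|^2\ge2\sigma E+\frac12\|\omega\|^2 .
\]
The operator $\kappa\mathcal H_\kappa$ is norm continuous in $\kappa$. Hence, if $\kappa_1<\kappa_0$ is close enough to $\kappa_0$, solutions of \eqref{primal} satisfy $dE/d\tau\ge2\sigma E$ on $[\tau_0,\tau_1]$.

We have $E(\omega_*)>0$ and
\[
\omega_*=-\Theta'(U-z)^{-1}G_{\kappa_0}\omega_*\in\Theta'L^2.
\]
By density, there is $e_0\in\G^{1/2,\lambda_0}$ with $E(\Theta'e_0)>0$. Let $\zeta_0$ solve \eqref{dual} with $\zeta_0(\tau_0)=e_0$, and set $\bar\omega=\Theta'\zeta_0(\tau_1)$. Then
\[
E(\bar\omega)\ge e^{2\sigma(\tau_1-\tau_0)}E(\Theta'e_0)>0.
\]
Consequently $\|\bar\omega\|\gtrsim e^{\sigma(\tau_1-\tau_0)}$ and $\|\bar\omega\|\le C\|P\bar\omega\|$.

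Since $P$ has finite rank, $\|P\omega\|\le\sum_i|(\omega,p_i)|$ for finitely many fixed $p_i\in L^2$. Choose $\tilde p_i\in\G^{1/2,\lambda_0}$ with $\sum_i\|p_i-\tilde p_i\|\le(2C)^{-1}$. Then
\[
\|\bar\omega\|\le2C\sum_i|(\bar\omega,\tilde p_i)|.
\]
Let $\mathcal E$ consist of $e_0$ and the $\tilde p_i$, and let $\zeta_1(\tau_1)$ be the $\tilde p_i$ that gives the largest term. Since $\tau_1-\tau_0$ is a fixed multiple of $L$, the lemma follows.
\end{proof}

\subsection{A rough Gevrey estimate}
Let $\lambda_1=\lambda_0/(1+\gamma)$, and let $J$ be the multiplier in $y$ with symbol
\[
J(\eta)=\exp\big(\lambda_1(1+N^2+\eta^2)^{\frac14}\big).
\]

\begin{lemma}\label{lem-rough}
For $j=0,1$ and large $L$, we have $\|J\zeta_j(\tau_{in})\|\le e^{CL}$.
\end{lemma}
\begin{proof}
The symbol satisfies
\begin{equation}\label{J}
J(\eta)\le e^{\lambda_0|\eta-\eta'|^{1/2}}J(\eta'),\qquad |\pa_\eta\log J|\le\lambda_0N^{-\frac12}.
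\end{equation}
Since $\Theta\in\G^{1/2,2\lambda_0}$ and $0\le\kappa G_\kappa\le1$, Young's inequality gives the operator bounds
\[
\|[J,U]J^{-1}\|\lesssim N^{-\frac12},\qquad \|J\kappa G_\kappa\Theta'J^{-1}\|\lesssim1 .
\]
So \eqref{dual} has a bounded generator for the norm $\|J\,\cdot\|$. As $U$ is real,
\[
\Big|\frac d{d\tau}\|J\zeta_j\|\Big|\lesssim\big(\kappa N^{-\frac12}+1\big)\|J\zeta_j\|.
\]
We have $N^{-1/2}\int_{\tau_{in}}^\infty\kappa\,d\tau=L$ and $\tau_j\lesssim L$. Moreover,
\[
\|J\zeta_j(\tau_j)\|\le e^{\lambda_1\sqrt N}\|\zeta_j(\tau_j)\|_{\G^{1/2,\lambda_0}}\lesssim e^{\lambda_0L}.
\]
Gronwall's inequality finishes the proof.
\end{proof}

\subsection{Choice of the initial datum}
Let $\varphi\in\G^{1/2,2\lambda_0}(\R)$ be supported in $[-R,R]$, with $0\le\varphi\le1$ and $\varphi=1$ on the support of $\Theta$. The pairing in Lemma \ref{lem-band} is conserved. Evaluating it at $\tau_{in}$, we find
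\[
e^{c_0L}\le\|\Theta'\|_{L^\infty}\|\varphi\zeta_0(\tau_{in})\|\,\|\varphi\zeta_1(\tau_{in})\|.
\]
So for large $L$ there is $j\in\{0,1\}$ with $b:=\|\varphi\zeta_j(\tau_{in})\|\ge e^{c_0L/3}$.

Let $\omega$ solve \eqref{primal} with $\omega(\tau_{in})=\varphi^2\zeta_j(\tau_{in})$. Then $(\omega,\zeta_j)=b^2$ at all times. Since $\zeta_j(\tau_j)\in\mathcal E$, we get
\[
\|\omega(\tau_j)\|\gtrsim b^2 .
\]
On the other hand, $\|\omega(\tau_{in})\|\le b$. By \eqref{J} and Lemma \ref{lem-rough}, $\|J\omega(\tau_{in})\|\le e^{CL}$. Take $\vartheta=\min(1,\frac{c_0}{12C})$. H\"older's inequality gives
\[
\|J^\vartheta\omega(\tau_{in})\|\le b^{1-\vartheta}e^{\vartheta CL}\le b\,e^{c_0L/12}.
\]
Therefore $\|\omega(\tau_j)\|\ge e^{c_0L/5}\|J^\vartheta\omega(\tau_{in})\|$ for large $L$.

The operator $\mathcal L$ is real, so $f_1=\mathrm{Re}(e^{iNx}\omega)$ solves the linear equation. Its $L^2$ norm is $\sqrt\pi\|\omega\|$, and its $\G^{1/2,\vartheta\lambda_1}$ norm is $\sqrt\pi\|J^\vartheta\omega\|$. After normalizing $f_1$, we obtain Proposition \ref{prop-lin} with $c_1=\min(c_0/5,\vartheta\lambda_0)$. \qed

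\section{Nonlinear growth}\label{sec-nl}
This section proves Proposition \ref{prop-nl}. All functions are real and $\frac{2\pi}N$-periodic in $x$, and $\tau\in[\tau_{in},\tau_1]$. The constants do not depend on $N$ or $\gamma$.

\subsection{Sobolev estimates}
For an integer $q\ge0$ and $0<\rho\le1$, let
\[
(f,g)_{q,\rho}=\sum_{n_1+n_2\le q}\rho^{2n_2}(D^nf,D^ng),\qquad D^n=D_1^{n_1}D_2^{n_2}.
\]
We denote the associated norm by $\|\cdot\|_{q,\rho}$, and write $\|\cdot\|_{(q)}=\|\cdot\|_{q,1}$. For a fixed function these norms are nonincreasing in $\tau$, so their time dependence has a favorable sign in energy estimates.

\begin{lemma}\label{lem-Q}
For $q\ge2$,
\[
\|Q(f,g)\|_{(q)}\le C_q\|f\|_{(q)}\|g\|_{(q+1)},\qquad |(Q(f,g),g)_{3,1}|\le C\|f\|_{(3)}\|g\|_{(3)}^2 .
\]
\end{lemma}
\begin{proof}
The frequencies of $D$ are $\Xi=(\kappa l,\eta)$, with $l\in\mathbb Z$ and $\kappa\ge\kappa_1$. Since $\sum_l\int\langle\Xi\rangle^{-4}d\eta\le C$, we have $\|\widehat f\|_{L^1}\lesssim\|f\|_{(2)}$. The symbol of $D^\perp|D|^{-1}$ has modulus one, so the first bound follows from Young's inequality.

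For the second bound we use $(Q(f,D^ng),D^ng)=0$. The remaining commutator is controlled by Young's inequality and
\[
|\Xi^n-(\Xi')^n|\,|\Xi'|\lesssim\langle\Xi''\rangle\langle\Xi'\rangle^3+\langle\Xi''\rangle^3\langle\Xi'\rangle,
\]
which holds for $\Xi=\Xi'+\Xi''$ and $|n|\le3$.
\end{proof}

The next lemma says that $\mathcal L$ is almost skew-adjoint at high frequencies.

\begin{lemma}\label{lem-L}
For $q\ge0$ and $0<\rho\le1$,
\[
|(\mathcal Lf,f)_{q,\rho}|\le C_q\,\rho\|f\|_{q,\rho}^2+C_q\,\rho^{-2q}\|P_{\ne}f\|^2 .
\]
\end{lemma}
\begin{proof}
Apply $\rho^{n_2}D^n$ to $\mathcal Lf$. When $j\ge1$ derivatives fall on a coefficient, we obtain multiples of
\[
\rho^{n_2}U^{(j)}D_1^{n_1+1}D_2^{n_2-j}f,\qquad \rho^{n_2}\Theta^{(j+1)}D_1|D|^{-1}D_1^{n_1}D_2^{n_2-j}f.
\]
Their $L^2$ norms are at most $C_q\rho\|f\|_{q,\rho}$.

It remains to estimate $(\mathcal Lg,g)$ for $g=\rho^{n_2}D^nf$. Both $UD_1$ and $D_1|D|^{-1}$ are skew-adjoint, so
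\[
(\mathcal Lg,g)=\frac12\big([\Theta',D_1|D|^{-1}]g,g\big).
\]
The commutator preserves the $x$-frequency and vanishes on the zero mode. On the other modes, its kernel in $\eta$ is bounded by
\[
C|\widehat{\Theta'}(\eta-\eta')|\min\Big(1,\frac{|\eta-\eta'|}{\max(|\Xi|,|\Xi'|)}\Big).
\]
The pairs with $\max(|\Xi|,|\Xi'|)\ge\rho^{-1}$ contribute at most $C\rho\|g\|^2$. The other pairs contribute at most
\[
C\|\mathbf 1_{|D|\le1/\rho}P_{\ne}g\|^2\le C\rho^{-2q}\|P_{\ne}f\|^2.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor-L}
Let $\alpha,K>0$ and $\pa_\tau f+\mathcal Lf=F$. Suppose that $\|f(\tau_{in})\|_{(q)}\le K$ and that
\[
\|P_{\ne}f(\tau)\|+\|F(\tau)\|_{(q)}\le Ke^{\alpha\tau}\quad\text{on }[\tau_{in},\tau_1].
\]
Then $\|f(\tau)\|_{(q)}\le C_{q,\alpha}Ke^{\alpha\tau}$ on $[\tau_{in},\tau_1]$.
\end{corollary}
\begin{proof}
For $\rho=\rho(q,\alpha)$ small enough, Lemma \ref{lem-L} gives
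\[
\frac d{d\tau}\|f\|_{q,\rho}^2\le\alpha\|f\|_{q,\rho}^2+C_{q,\alpha}K^2e^{2\alpha\tau}.
\]
Apply Gronwall's inequality, and use $\|f\|_{(q)}\le\rho^{-q}\|f\|_{q,\rho}$.
\end{proof}

\subsection{The approximate solution}
By Lemmas \ref{lem-Q} and \ref{lem-L}, there is a constant $C_0$ such that
\begin{equation}\label{C0}
\big|\big(\mathcal Lh+Q(g+h,h)+Q(h,g),\,h\big)_{3,1}\big|\le C_0\|h\|_{(3)}^2
\end{equation}
whenever $\|g\|_{(4)}\le1$ and $\|h\|_{(3)}\le1$. Set $\alpha=\frac12c_1\sqrt{\kappa_1}$, so that $\alpha\tau_1=\frac12c_1L$. Fix an integer $m\geq1$ with
\begin{equation}\label{m}
(m+1)\alpha\ge C_0+1 .
\end{equation}

Let $f_1$ be given by Proposition \ref{prop-lin}. For $2\le j\le m$, define $f_j$ by
\[
\pa_\tau f_j+\mathcal Lf_j=-\sum_{i=1}^{j-1}Q(f_i,f_{j-i}),\qquad f_j(\tau_{in})=0 .
\]
These linear equations have solutions in every Sobolev space. Put
\begin{equation}\label{M}
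\mathcal M=\max_{1\le j\le m}\ \max_{\tau_{in}\le\tau\le\tau_1}e^{-\alpha\tau}\|P_{\ne}f_j(\tau)\|^{1/j},
\end{equation}
and let the maximum be attained at $(j_*,\tau_*)$. Proposition \ref{prop-lin} gives $\mathcal M\ge e^{c_1L/2}$.

We claim that, for large $N$,
\begin{equation}\label{fj}
\|f_j(\tau)\|_{(m+4-j)}\le C(\mathcal Me^{\alpha\tau})^j,\qquad 1\le j\le m.
\end{equation}
By \eqref{M}, $\|P_{\ne}f_j\|\le(\mathcal Me^{\alpha\tau})^j$. At $\tau_{in}$ we have $D=\nabla$, so the Gevrey bound on $f_1(\tau_{in})$ bounds $\|f_1(\tau_{in})\|_{(m+3)}$ independently of $N$. For large $N$ this norm is at most $\mathcal M$. Thus Corollary \ref{cor-L} gives \eqref{fj} for $j=1$.

Suppose that \eqref{fj} holds for all indices below $j$. By Lemma \ref{lem-Q}, the source in the equation for $f_j$ has $\|\cdot\|_{(m+4-j)}$ norm at most $C(\mathcal Me^{\alpha\tau})^j$. Corollary \ref{cor-L}, with $j\alpha$ in place of $\alpha$, gives \eqref{fj} for $j$. This proves the claim.

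\subsection{The remainder and the lower bound}
Let $\delta_0\in(0,1)$ be a small constant, and set
\[
a_0=\frac{\delta_0}{\mathcal Me^{\alpha\tau_*}}\le e^{-c_1L/2},\qquad d(\tau)=\delta_0e^{-\alpha(\tau_*-\tau)} .
\]
For $a\in[0,a_0]$, write the solution of \eqref{fast} with datum $af_1(\tau_{in})$ as
\[
f=g+h,\qquad g=\sum_{j=1}^ma^jf_j .
\]
By \eqref{fj}, $a^j\|f_j\|_{(4)}\le Cd(\tau)^j$. Hence $\|g\|_{(4)}\le1$ on $[\tau_{in},\tau_*]$ if $\delta_0$ is small. The remainder vanishes at $\tau_{in}$ and solves
\[
\pa_\tau h+\mathcal Lh+Q(g+h,h)+Q(h,g)=-\sum_{\substack{i,j\le m\\ i+j>m}}a^{i+j}Q(f_i,f_j).
\]
For $\tau\le\tau_*$, and as long as $\|h\|_{(3)}\le1$, \eqref{C0} and Lemma \ref{lem-Q} give
\[
\frac d{d\tau}\|h\|_{(3)}\le C_0\|h\|_{(3)}+Cd(\tau)^{m+1}.
\]
By \eqref{m}, this implies
\begin{equation}\label{h}
\|h(\tau)\|_{(3)}\le Cd(\tau)^{m+1}\le C\delta_0^{m+1},
\end{equation}
with $C$ independent of $\delta_0$. For small $\delta_0$, a continuity argument shows that $f$ is smooth on $[\tau_{in},\tau_*]$ and that \eqref{h} holds there, for every $a\in[0,a_0]$.

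Consider the $L^2$-valued polynomial
\[
\mathcal P(b)=\sum_{j=1}^mb^j\,a_0^jP_{\ne}f_j(\tau_*),\qquad b\in[0,1].
\]
By the choice of $(j_*,\tau_*)$, its coefficient of degree $j_*$ has norm exactly $\delta_0^{j_*}\ge\delta_0^m$. By Lagrange interpolation at $m+1$ points, every coefficient has norm at most $C_m\max_{[0,1]}\|\mathcal P\|$. So $\|\mathcal P(b)\|\ge\delta_0^m/C_m$ for some $b\in[0,1]$. With $a=ba_0$, we obtain from \eqref{h} that
\[
\|P_{\ne}f(\tau_*)\|\ge\frac{\delta_0^m}{C_m}-C\delta_0^{m+1}\ge\frac{\delta_0^m}{2C_m},
\]
provided $\delta_0$ is small enough. This proves Proposition \ref{prop-nl}. \qed

\appendix
\section{Spectral instability of symmetric filaments}\label{app}
We prove Proposition \ref{prop-spec}. The sign condition on $-\Theta'/U$ used below is the SQG analogue of the one used by Lin \cite{Lin} for shear flows of the Euler equations.

Since $\Theta=\int_0^\infty(-\Theta'(a))\mathbf 1_{[-a,a]}\,da$, we have
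\[
U(y)=\frac1\pi\int_0^\infty(-\Theta'(a))\log\Big|\frac{y+a}{y-a}\Big|\,da .
\]
So $U$ is odd, and positive for $y>0$. The logarithm is at least $2y/a$ for $0<y<a$, so $U(y)\gtrsim y$ for small $y>0$. Hence $K=-\Theta'/U$ is bounded, even, nonnegative, nonzero and compactly supported.

\emph{Step 1: choice of $\kappa$.} The operator $\mathcal K_\kappa=\sqrt KG_\kappa\sqrt K$ is compact, nonnegative and norm continuous in $\kappa>0$. Its norm tends to $0$ as $\kappa\to\infty$. It tends to $\infty$ as $\kappa\to0$, because $\widehat K(0)>0$ forces $(G_\kappa K,K)\to\infty$.

The kernel of $G_\kappa$ is a modified Bessel function and is strictly positive. By the Perron--Frobenius theorem on $L^2(\{K>0\})$, the top eigenvalue of $\mathcal K_\kappa$ is simple, with a nonnegative normalized eigenfunction $e$. By symmetry, $e$ is even.

Let $\kappa_*$ be the smallest $\kappa$ with $\|\mathcal K_\kappa\|=1$, and fix $\kappa$ slightly below $\kappa_*$. Then the top eigenvalue exceeds $1$ and all the others are less than $1$. So $S=1-\mathcal K_\kappa$ is invertible and preserves parity. It satisfies $c\le S\le1$ on $e^\perp$, which contains the odd functions. Moreover,
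\[
(S^{-1}e,e)<0,\qquad (S^{-1}\phi,\phi)\ge\|\phi\|^2-C(\phi,e)^2\quad\text{for real }\phi.
\]

\emph{Step 2: a self-adjoint family.} For $\sigma>0$, consider
\[
\mathcal A_\sigma=USU+\sigma^2S^{-1}
\]
on the real even functions in $L^2(\R)$. It differs from $U^2+\sigma^2$ by a compact operator, so its essential spectrum lies in $[\sigma^2,\infty)$. For large $\sigma$ we have $(\mathcal A_\sigma e,e)<0$.

If $\phi$ is even, then $U\phi$ is odd. By Step 1 and the Cauchy--Schwarz inequality,
\begin{align*}
(\mathcal A_\sigma\phi,\phi)&\ge\int(cU^2+\sigma^2)\phi^2\,dy-C\sigma^2(\phi,e)^2\\
&\ge\Big(1-C\int\frac{\sigma^2e(y)^2}{cU^2+\sigma^2}\,dy\Big)\int(cU^2+\sigma^2)\phi^2\,dy .
\end{align*}
Since $U\ne0$ almost everywhere, the integral in parentheses tends to $0$ as $\sigma\to0$. So the bottom of the spectrum of $\mathcal A_\sigma$ is positive for small $\sigma$. By continuity it vanishes at some $\sigma>0$. As $0$ is not in the essential spectrum, there is an even $\phi\ne0$ with $\mathcal A_\sigma\phi=0$.

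\emph{Step 3: the growing mode.} Put $\psi=S^{-1}\phi-i\sigma^{-1}U\phi\ne0$. Using $USU\phi=-\sigma^2S^{-1}\phi$, we find
\[
US\psi=U\phi+i\sigma S^{-1}\phi=i\sigma\psi .
\]
Let $\omega=\sqrt K\psi$. Since $\mathcal H_\kappa=U(1-KG_\kappa)$,
\[
\mathcal H_\kappa\omega=\sqrt K\,US\psi=i\sigma\omega .
\]
If $\omega=0$, then $S\psi=\psi$ and $(U-i\sigma)\psi=0$, which is impossible. Hence $i\sigma$ is an eigenvalue of $\mathcal H_\kappa$. \qed

\end{document}
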